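# Compact Kähler manifolds with a locally homogeneous holomorphic structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the compact Kähler manifolds that are locally modelled on a complex homogeneous space, in every dimension and for every model. Up to a finite étale cover, each is a bundle of flag manifolds over a Kuga family of complex tori over a locally Hermitian symmetric variety. In particular, its universal cover is the product of a bounded symmetric domain, a vector space and a flag manifold.

## 1. Introduction

Let a complex Lie group $G$ act holomorphically and transitively on a complex manifold $X$. A *$(G,X)$-structure* on a complex manifold $M$ is a holomorphic atlas with values in $X$ whose transition maps lie in $G$. Equivalently, it is a flat holomorphic Cartan geometry. When the model is unspecified, we call it a *locally homogeneous structure*.

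Every compact Riemann surface has such a structure, by uniformization. We determine which compact Kähler manifolds have one. All manifolds are connected.

### Previous results

Earlier classifications restrict the dimension, the model or the canonical class.

* **Particular models.** Affine, projective and quadric structures on surfaces and on Kähler–Einstein manifolds were treated by Inoue, Kobayashi and Ochiai [IKO, KO] and by Klingler [Kl]. Jahnke and Radloff classified the projective manifolds modelled on $\mathbb P^n$ [JR1] or on a quadric [JR2]. They discovered that certain Kuga families occur.
* **Definite or zero first Chern class.** If $c_1=0$, then $M$ is covered by a torus [BM10]. McKay [M13] treated flag models when $c_1\ge0$, and cominuscule models when $c_1<0$.
* **Projective manifolds.** Biswas and McKay [BM24] describe the general classification problem as open, and obtain results for algebraic models. McKay [M25] classifies geometries with flag models, even curved ones, on varieties of general type. In intermediate Kodaira dimension he shows, for irreducible flag models and assuming abundance, that a finite cover is an abelian group scheme. That statement does not identify the base or the period map.

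### The result

A *torus fibration* is a holomorphic submersion $f:M\to Y$ of compact Kähler manifolds whose fibres are complex tori. Let $\Lambda$ be the first homology lattice of a fibre. A Kähler class gives a monodromy invariant symplectic form $Q$ on $\Lambda_{\mathbb R}$.

Let $\mathfrak S$ be the Siegel space of $Q$-compatible complex structures $J$ on $\Lambda_{\mathbb R}$. We also regard its points as Hodge subspaces $F\subset\Lambda_{\mathbb C}$. The fibration has a period map $p:\widetilde Y\to\mathfrak S$.

**Definition.** A compact Kähler manifold is *of Kuga type* if it has a torus fibration such that

* $\widetilde Y=\Omega'\times\Omega''$ is a product of bounded symmetric domains, and
* $p$ is the projection to $\Omega'$, followed by a biholomorphism onto a complete totally geodesic complex submanifold of $\mathfrak S$.

The fibre and either domain may be a point. The definition does not depend on the Kähler class, because the geodesics of $\mathfrak S$ have the form $e^{ta}Je^{-ta}$ with $aJ=-Ja$, whatever $Q$ is.

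**Theorem A.** *Let $M$ be a compact Kähler manifold containing no rational curve. The following are equivalent.*

(a) *$M$ has a locally homogeneous structure.*

(b) *The universal cover $\widetilde M$ carries a finite dimensional complex Lie algebra $\mathfrak g$ of holomorphic vector fields which spans every tangent space and is normalized by $\pi_1(M)$.*

(c) *A finite étale cover of $M$ is of Kuga type.*

**Theorem B.** *Let $M$ be any compact Kähler manifold with a locally homogeneous structure. Then $M$ is a holomorphic bundle of flag manifolds over a manifold satisfying the conditions of Theorem A, and its structure is lifted from that base. Moreover*
$$\widetilde M\cong\Omega\times\mathbb C^g\times P,$$
*where $\Omega$ is a bounded symmetric domain and $P$ is a flag manifold.*

The main new assertion is (b)$\Rightarrow$(c). The model need not be compact or algebraic, and $M$ need not be projective. Abundance is not assumed: for the manifolds of Theorem A it follows from (c). Our theorems do not cover Cartan geometries that fail to be locally homogeneous.

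### Method

The key idea comes from [M13]: on a compact Kähler–Einstein manifold, a holomorphic tensor with equally many upper and lower indices is parallel. There it is applied to the tensors of a given cominuscule geometry. Here we use it to *construct* such a geometry.

First we fibre $M$ in tori over a manifold $Y$ with ample canonical bundle (§4). The algebra $\mathfrak g$ need not preserve this fibration. However, a maximum principle for harmonic metrics (§5) shows that the semisimple part of the monodromy group acts infinitesimally on $\widetilde Y$ with an open orbit. The second derivatives of this action form a parallel tensor, which forces the action to be everywhere transitive and cominuscule (§6).

## 2. Results used

Besides textbook results, we use the following.

**(R1)** [BM16, Theorem 2]. A holomorphic Cartan geometry on a compact Kähler manifold $M$ is the lift of a Cartan geometry on a compact Kähler manifold $M'$ containing no rational curve. The map $M\to M'$ is a holomorphic bundle of flag manifolds. Both geometries have the same Cartan connection, so if one is flat, so is the other.

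**(R2)** [CCE, Théorème 1]. Let $M$ be compact Kähler, and let $\rho$ be a linear representation of $\pi_1(M)$ whose image is torsion free and Zariski dense in a semisimple group. Then there is a holomorphic surjection $M\to B$ with connected fibres onto a normal projective variety of general type, possibly a point, such that $\rho$ has finite image on every fibre.

**(R3)** [Ou]. A compact Kähler manifold that is not uniruled has pseudoeffective canonical bundle.

**(R4)** (Aubin, Yau, Bochner, Kobayashi; see [Ko].) If $K_Y$ is ample, then $Y$ has a Kähler–Einstein metric. The bundles $\operatorname{Sym}^kT^*Y\otimes TY$ are semistable with respect to $K_Y$. Every holomorphic section of $(TY\otimes T^*Y)^{\otimes k}$ is parallel.

**(R5)** [M13, Theorem 1]. If $K_Y$ is ample and $Y$ has a holomorphic cominuscule geometry, then $\widetilde Y$ is a bounded symmetric domain. A flag manifold of a semisimple group is *cominuscule* if its isotropy representation is completely reducible.

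**(R6)** [Co], [Si, §1]. Let a flat bundle on a compact Kähler manifold have irreducible monodromy, with Zariski closure $R$. Then it has a Hermitian metric for which the flat connection is $\nabla+\theta+\theta^*$, where $\nabla$ is unitary, $\theta$ has type $(1,0)$, $\nabla^{0,1}\theta=0$ and $\theta\wedge\theta=0$. Both $\theta$ and $\theta^*$ take values in $\operatorname{Lie}R$.

**(R7)** [Gr, §7], [De, §1]. A polarized real variation of Hodge structure on a projective manifold has semisimple monodromy. Its spaces of monodromy invariant tensors are Hodge substructures at every point.

Until §8 we assume that $M$ has no rational curve and satisfies (b). We write $\pi=\pi_1(M)$ and $n=\dim M$, and let $\mathfrak g_x\subset\mathfrak g$ be the subalgebra of fields vanishing at $x$. We freely replace $M$ by finite étale covers.

## 3. Vector fields normalizing $\mathfrak g$

**Lemma 1.**

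(i) *Every germ of a holomorphic vector field normalizing $\mathfrak g$ extends to $\widetilde M$.*

(ii) *Let $\Pi$ be a group of biholomorphisms of $\widetilde M$ normalizing $\mathfrak g$, and let $A$ be its Zariski closure in $\operatorname{Aut}\mathfrak g$. Every semisimple subalgebra of $\operatorname{Lie}A$ lifts to a Lie algebra of holomorphic vector fields on $\widetilde M$, which acts on $\mathfrak g$ by the given derivations.*

*Proof.* (i) We use Nomizu's argument for Killing fields. The germ $\eta$ satisfies $[\eta,\xi]=\delta\xi$ for all $\xi\in\mathfrak g$, with $\delta\in\operatorname{End}\mathfrak g$ fixed. Take a coordinate ball on which $n$ elements of $\mathfrak g$ form a frame. There these equations express all first derivatives of $\eta$ as affine functions of $\eta$ with holomorphic coefficients. Integration along segments extends any germ of a solution to the ball, and the equations persist by the identity theorem. Now apply the monodromy theorem.

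This also shows that the normalizer $\mathfrak n$ of $\mathfrak g$ is finite dimensional, since $\eta$ is determined by $\delta$ and one value.

(ii) Fix $x$. Let $N\subset\operatorname{Aut}\mathfrak g$ be the algebraic subgroup preserving $\mathfrak g_x$, and let $I$ be the normal subgroup generated by $\exp(\operatorname{ad}\mathfrak g)$. The pair $(\mathfrak g,\mathfrak g_x)$ determines the local action near $x$, so $N$ acts by germs of biholomorphisms fixing $x$. By (i), the image of $\mathfrak n\to\operatorname{Der}\mathfrak g$ contains $\mathfrak d=\operatorname{ad}\mathfrak g+\operatorname{Lie}N$.

All isotropy algebras are conjugate under $I$, so the image of $\Pi$ lies in $IN$. Hence $A^0$ lies in the Zariski closure of the connected group $IN^0$, whose Lie algebra is $\mathfrak d$. By Chevalley's theorem, a linear Lie algebra and its algebraic hull have the same derived algebra. Thus every semisimple subalgebra of $\operatorname{Lie}A$ lies in $\mathfrak d$. It lifts to $\mathfrak n$ by Levi's theorem. ∎

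**Lemma 2.** *Let $(\Delta\times\mathbb C^g)/\Lambda$ be a holomorphic family of tori over a ball. Let $v\in\Lambda_{\mathbb R}$ act by $t_v(y,z)=(y,z+\tau_v(y))$, where $\tau_v$ is the real linear extension of the periods. Then every finite dimensional $\Lambda$-invariant complex space of holomorphic vector fields on $\Delta\times\mathbb C^g$ is $\Lambda_{\mathbb R}$-invariant.*

*Proof.* It suffices to treat a generalized eigenspace $E$ of $\Lambda$. Extend the action of $\Lambda$ on $E$ to a representation $\sigma$ of $\Lambda_{\mathbb R}$ with $e^{-c(v)}\sigma(v)$ unipotent, where $c:\Lambda_{\mathbb R}\to\mathbb C$ is real linear.

The function $v\mapsto t_{v*}\circ\sigma(-v)$ takes values in linear maps from $E$ to vector fields, and is $\Lambda$-periodic. Its Fourier coefficient $\iota_m$, for $m\in\operatorname{Hom}(\Lambda,\mathbb Z)$, satisfies
$$t_{v*}\iota_m=e^{2\pi i\,m(v)}\iota_m\sigma(v).$$
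If $\iota_m\ne0$, its image therefore contains a holomorphic field $\eta\neq0$ with $t_{v*}\eta=e^{\ell(v)}\eta$, where $\ell=c+2\pi i\,m$.

For $y$ in a dense open set, $\eta$ does not vanish identically on $\{y\}\times\mathbb C^g$. On such a fibre, choose a nonzero $\Delta$-component $u$ of $\eta$ if there is one, and a nonzero $\mathbb C^g$-component otherwise. In either case
$$u(z-\tau_v(y))=e^{\ell(v)}u(z).$$
Since $u$ is holomorphic, $\ell$ is complex linear for the complex structure at $y$.

A real valued complex linear form is zero, so only one $m$ can occur. Thus $t_{v*}\sigma(-v)=e^{2\pi i\,m(v)}\iota_m$. Setting $v=0$ shows that $\iota_m$ is the inclusion of $E$. Hence $t_{v*}E=E$. ∎

## 4. The torus fibration

The next lemma adapts the classical splitting argument for torus actions on Kähler manifolds, going back to Blanchard and Matsushima. It holds for any compact Kähler manifold $M$.

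**Lemma 3.** *Let $\Lambda$ be a lattice with a linear action of $\pi$. Suppose that $\Lambda_{\mathbb R}$ acts smoothly on $\widetilde M$ by biholomorphisms $t_v$, with $t_\Lambda\subset\pi$ and $\gamma t_v\gamma^{-1}=t_{\gamma v}$. Suppose that on a dense open set the action is locally free and the orbits have complex tangent spaces.*

*Then there is a closed complex submanifold $\widetilde Y\subset\widetilde M$ such that $(y,v)\mapsto t_vy$ is a diffeomorphism $\widetilde Y\times\Lambda_{\mathbb R}\to\widetilde M$. The projection to $\widetilde Y$ is holomorphic. The group $\Pi=\pi\cdot\Lambda_{\mathbb R}$ equals $\Lambda_{\mathbb R}\rtimes\Gamma$, where $\Gamma$ is the stabilizer of $\widetilde Y$, and $\Gamma$ preserves a Kähler form on $\widetilde Y$.*

*Proof.* Lift a Kähler form from $M$ and average it over $\Lambda_{\mathbb R}/\Lambda$. This gives a $\Pi$-invariant Kähler form $\omega$. Let $\xi_v$ be the real vector field generating $t_v$. These fields commute and preserve $\omega$. Therefore $\iota_{\xi_v}\omega$ is closed, and $Q(v,w)=\omega(\xi_v,\xi_w)$ is constant. The form $Q$ is $\pi$-invariant. It is nondegenerate, as one sees at a general point.

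Since $\widetilde M$ is simply connected, there is a map $\mu:\widetilde M\to\Lambda_{\mathbb R}$ with $Q(v,d\mu)=\iota_{\xi_v}\omega$. It satisfies
$$\mu(t_vx)=\mu(x)+v,\qquad \mu(\gamma x)=\gamma\mu(x)+c(\gamma)\quad(\gamma\in\pi),$$
with $c(\gamma)$ constant. Put $\widetilde Y=\mu^{-1}(0)$. The first identity gives the product decomposition. The second shows that $t_{-c(\gamma)}\gamma$ preserves $\widetilde Y$.

By continuity all orbits have complex tangent spaces. The level sets of $\mu$ are $\omega$-orthogonal to the orbits, so they are complex too. The differential of the projection is therefore complex linear. Finally, restrict $\omega$ to $\widetilde Y$. ∎

**Proposition 4.** *After passing to a finite étale cover of $M$, there is an action as in Lemma 3 which normalizes $\mathfrak g$ and has the following properties. The group $\Gamma$ acts freely on $\widetilde Y$, the map $M\to Y=\Gamma\backslash\widetilde Y$ is a torus fibration, and $K_Y$ is ample.*

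*Proof.* **Step 1: general fibres.** After a finite cover, the Zariski closure $A_0$ of $\pi$ in $\operatorname{Aut}\mathfrak g$ is connected. By Selberg's lemma we may also assume that the image of $\pi$ in $A_0/\operatorname{Rad}A_0$ is torsion free. Apply (R2) to this representation to obtain $M\to B$. Let $Z$ be a general fibre.

The group $\pi_1(Z)$ acts on $\mathfrak g$ through the connected solvable group $\operatorname{Rad}A_0$. So the flat bundle $\bigwedge^n\mathfrak g$ on $Z$ has a complete flag of flat subbundles. This bundle surjects onto $K_M^{-1}|_Z\cong K_Z^{-1}$. The first member of the flag with nonzero image yields a nonzero map from a flat line bundle to $K_Z^{-1}$. Hence $c_1(Z)$ is the class of an effective divisor. By (R3), $K_Z$ is pseudoeffective, so $c_1(Z)=0$.

By the Beauville–Bogomolov theorem, $Z$ is finitely covered by the product of a torus and a simply connected manifold $Z'$. The immersion $Z'\to M$ lifts to $\widetilde M$. Thus $TM|_{Z'}$ is globally generated with $c_1=0$, and hence trivial. It follows that $T^*Z'$ is globally generated. But $Z'$ has no nonzero holomorphic $1$-form, so it is a point. Therefore $Z$ is a finite étale quotient of a torus.

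**Step 2: translation fields.** Let $M^\circ$ be the preimage of a dense Zariski open set over which $B$ is smooth and $M\to B$ is a submersion. Its preimage $\widetilde M^\circ$ in $\widetilde M$ is connected, being the complement of a proper analytic subset.

The translation lattices $\Lambda\subset\pi_1(Z)$ form a local system on $M^\circ$. Over a small ball in the base, the corresponding finite cover is a family as in Lemma 2. By that lemma, the fields $\xi_\lambda=\tau_\lambda(y)\cdot\partial_z$ normalize $\mathfrak g$. By Lemma 1(i) they extend to $\widetilde M$.

These lattices of germs are canonical, and are analytic continuations of one another along $\widetilde M^\circ$. We obtain a single $\pi$-invariant lattice $\Lambda$ of commuting holomorphic vector fields on $\widetilde M$. Extend $\lambda\mapsto\xi_\lambda$ complex linearly to $\Lambda_{\mathbb C}$.

**Step 3: completeness.** A Kähler class of $M$ gives a $\pi$-invariant symplectic form on $\Lambda_{\mathbb R}$. Consider the equivariant period map
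$$\widetilde M^\circ\to\mathfrak S,\qquad x\mapsto F_x=\{v\in\Lambda_{\mathbb C}:\xi_v(x)=0\}.$$
Since $\mathfrak S$ is biholomorphic to a bounded convex domain, Riemann's extension theorem and the maximum principle extend it to $\widetilde M\to\mathfrak S$.

Let $|v|_x$ be the Hodge norm defined by $F_x$. By equivariance and compactness of $M$,
$$|\xi_v(x)|\le C|v|_x\qquad(x\in\widetilde M,\ v\in\Lambda_{\mathbb R}).$$
The derivative of the period map along $\xi_v$ vanishes on $\widetilde M^\circ$, hence everywhere. So every trajectory of $\xi_v$ has bounded speed, and $\xi_v$ is complete.

The time-one flows define an action $t_v$ of $\Lambda_{\mathbb R}$ normalizing $\mathfrak g$. For $\lambda\in\Lambda$, the map $t_\lambda$ covers the identity of $M^\circ$, so it lies in $\pi$. Lemma 3 now applies.

**Step 4: the quotient.** The kernel of the surjection $\pi\to\Gamma$ is a discrete subgroup of $\Lambda_{\mathbb R}$ containing $\Lambda$. It is therefore a lattice, which we rename $\Lambda$. The group $\Gamma\cong\pi/\Lambda$ acts properly discontinuously and cocompactly on $\widetilde M/\Lambda$. The same holds on $\widetilde Y$, because $\widetilde M/\Lambda\to\widetilde Y$ is proper.

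A biholomorphism of $\widetilde M$ that fixes a point and acts trivially on $\mathfrak g$ is the identity, since it commutes with the local flows of $\mathfrak g$. Hence the finite stabilizers $\Gamma_y$ inject into $\operatorname{Aut}\mathfrak g$. By Selberg's lemma, a finite index subgroup of $\Gamma$ acts freely. After the corresponding cover, $M\to Y$ is a torus fibration.

The induced surjection $Y\to B$ is generically finite, so $Y$ is of general type. Being Kähler, it is projective. It contains no rational curve, because such a curve would lift to $\widetilde Y\subset\widetilde M$. Write $K_Y\equiv C+E$ with $\mathbb Q$-divisors $C$ ample and $E$ effective. For small rational $\varepsilon>0$, the cone theorem shows that $K_Y+\varepsilon E$ is nef. Thus $(1+\varepsilon)K_Y\equiv(K_Y+\varepsilon E)+\varepsilon C$ is ample. ∎

The $\Gamma$-equivariant line bundle $K_{\widetilde M}|_{\widetilde Y}$ descends to
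$$L=K_Y\otimes\det(\Lambda_{\mathbb C}/F)^*.$$
The second factor is the Hodge line bundle, which is semipositive. Hence **$L$ is ample**.

## 5. A dimension bound

The next lemma is in the spirit of the rank bounds of Siu, Sampson and Carlson–Toledo [CT], which also exploit $\theta\wedge\theta=0$. We write $\mathbb P(U)$ for the space of lines in $U$.

**Lemma 5.** *Let $L$ be an ample line bundle on a projective manifold $Y$. Let $U\ne0$ be a finite dimensional irreducible $\pi_1(Y)$-submodule of $H^0(\widetilde Y,L^{-1})$, and let $R\subset\mathrm{GL}(U)$ be the Zariski closure of the monodromy. Then every closed $R$-orbit $O\subset\mathbb P(U)$ has $\dim O\ge\dim Y$.*

*Proof.* Give $L$ a metric of positive curvature. Let $\|\cdot\|_y$ be the equivariant family of norms on $U$ given by (R6). The continuous function
$$(y,[e])\mapsto |e(y)|/\|e\|_y$$
descends to the compact space $\pi_1(Y)\backslash(\widetilde Y\times O)$. Let it attain its positive maximum at $(y_0,[e])$, with $\|e\|_{y_0}=1$.

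Since $e$ is a holomorphic section of $L^{-1}$, the function $\log|e(y)|^2$ is strictly plurisubharmonic near $y_0$. Therefore $\log\|e\|_y^2$ has positive definite Levi form at $y_0$.

We compute this Levi form, taking inner products to be linear in the first variable. Let $v$ be a local holomorphic vector field and put $a=\theta(v)$. As $e$ is a flat section, $\nabla_ve=-ae$ and $\nabla_{\bar v}e=-a^*e$. Also $\nabla_{\bar v}a=0$. Hence
$$v\|e\|^2=-2\langle ae,e\rangle,\qquad \bar v\,v\|e\|^2=2\|ae\|^2+2\|a^*e\|^2.$$
Writing $\perp$ for orthogonal projection to $e^\perp$, we get at $y_0$
$$\bar v\,v\log\|e\|^2=2\|(ae)^\perp\|^2+2\|(a^*e)^\perp\|^2.\tag{1}$$

Let $E$ be the projection of $(\operatorname{Lie}R)e$ to $e^\perp$, so that $\dim E=\dim O$. Define complex linear maps $\alpha:T_{y_0}\widetilde Y\to E$ and $\beta:T_{y_0}\widetilde Y\to E^*$ by
$$\alpha(v)=(\theta(v)e)^\perp,\qquad \beta(v)=\langle\,\cdot\,,(\theta(v)^*e)^\perp\rangle .$$
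By (1), the map $(\alpha,\beta)$ is injective. Moreover
$$\beta(v)(\alpha(w))=\langle\theta(v)\theta(w)e,e\rangle-\langle\theta(v)e,e\rangle\langle\theta(w)e,e\rangle$$
is symmetric in $v$ and $w$, because $\theta\wedge\theta=0$. So the image of $(\alpha,\beta)$ is isotropic for the standard symplectic form on $E\oplus E^*$. This gives $\dim Y\le\dim E$. ∎

## 6. Parallel tensors force transitivity

**Proposition 6.** *Let $Y$ be a projective manifold of dimension $d>0$ with $K_Y$ ample. Let $\mathfrak l$ be a complex semisimple Lie algebra of holomorphic vector fields on $\widetilde Y$, normalized by $\pi_1(Y)$ and transitive at some point. Then $\mathfrak l$ is transitive everywhere. Moreover, the Killing orthogonal $\mathfrak l_y^\perp$ of each isotropy algebra lies in $\mathfrak l_y$ and acts trivially on $T_y\widetilde Y$.*

*Proof.* We use the filtration by vanishing order, as in Kobayashi and Nagano's work on filtered Lie algebras. At a point $y$, let $\mathfrak l^j$ consist of the fields whose $j$-jet vanishes, and put $\mathfrak l^{-1}=\mathfrak l$. This filtration is finite and satisfies $[\mathfrak l^i,\mathfrak l^j]\subset\mathfrak l^{i+j}$.

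If $a\in\mathfrak l^i$, $b\in\mathfrak l^j$ and $i+j>0$, then $\operatorname{ad}a\operatorname{ad}b$ is nilpotent. Since the Killing form is nondegenerate,
$$\mathfrak l^2=0,\qquad \mathfrak l^1\subset(\mathfrak l^0)^\perp.\tag{2}$$
At a general point, $(\mathfrak l^0)^\perp$ has dimension $d$.

Write $T=TY$. Let $V$ be the flat bundle on $Y$ with fibre $\mathfrak l$, and let $V^j$ be the kernel sheaf of the jet map $V\to J^jT$. There are inclusions of sheaves
$$V/V^0\subset T,\qquad V^0/V^1\subset T^*\otimes T,\qquad V^1\subset\operatorname{Sym}^2T^*\otimes T.$$
Normalize degrees so that $T^*$ has slope $1$. By (R4), the three ambient bundles are semistable of slopes $-1$, $0$ and $1$. Together with (2), this gives
$$0=\deg V\le-d+\operatorname{rk}V^1\le0.$$
Therefore $\mathfrak l^1=(\mathfrak l^0)^\perp$ at a general point.

Let $\iota:T^*\to V^*\cong V$ be the transpose of the evaluation map. The composite $T^*\to V\to J^1T$ vanishes at a general point, and hence everywhere. So $T^*\to V\to J^2T$ defines a holomorphic bundle map
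$$\tau:T^*\to\operatorname{Sym}^2T^*\otimes T.$$
By (2), it is injective at a general point.

The tensor $\tau$ has two upper and two lower indices. By (R4) it is parallel, so it is injective at every point. Hence $\iota$ is injective at every point, which says that $\mathfrak l$ is transitive everywhere. All isotropy algebras are now conjugate, so $\mathfrak l^1=(\mathfrak l^0)^\perp$ at every point. ∎

## 7. Proof that (b) implies (c)

Take the fibration of Proposition 4 and let $d=\dim Y$. If $d=0$, then $M$ is a torus, so assume $d>0$.

Let $\mathfrak a=\{\xi_v:v\in\Lambda_{\mathbb C}\}$. Replace $\mathfrak g$ by the Lie algebra $\mathfrak g+\mathfrak a$, which is still normalized by $\Pi=\Lambda_{\mathbb R}\rtimes\Gamma$. Let $A$ be the Zariski closure of $\Pi$ in $\operatorname{Aut}\mathfrak g$. After replacing $\Gamma$ by a finite index subgroup, $A$ is connected.

Write $A=S\cdot\operatorname{Rad}A$ with $S$ connected and semisimple. The Zariski closure of $\Lambda_{\mathbb R}$ is connected, abelian and normal, so it lies in $\operatorname{Rad}A$.

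By Lemma 1(ii), $\mathfrak s=\operatorname{Lie}S$ acts on $\widetilde M$ by holomorphic vector fields. These normalize $\mathfrak a$, because $\mathfrak a$ is $A$-invariant. They therefore project to $\widetilde Y$. Let $\mathfrak l$ be the resulting semisimple algebra of holomorphic vector fields on $\widetilde Y$.

### The base is locally symmetric

The map $\bigwedge^n\mathfrak g\to H^0(\widetilde M,K_{\widetilde M}^{-1})$ is nonzero and $\Pi$-equivariant. Its kernel is $A$-invariant by Zariski density. Its image is thus an $A$-module, on which $\mathfrak s$ acts by Lie derivatives. Choose an irreducible $A$-submodule $U$ of this image.

The radical of $A$, and in particular $\Lambda_{\mathbb R}$, acts on $U$ by scalars. Consequently $U$ is irreducible under both $S$ and $\Gamma$, and the Zariski closure of $\Gamma$ in $\mathrm{PGL}(U)$ is the image of $S$. For the same reason, restriction to $\widetilde Y$ embeds $U$ in $H^0(\widetilde Y,L^{-1})$.

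The group $S$ has exactly one closed orbit in $\mathbb P(U)$, and exactly one closed orbit $\check Y$ in $\mathbb P(U^*)$. These have the same dimension, since they are quotients of $S$ by opposite parabolic subgroups. Lemma 5 gives $\dim\check Y\ge d$.

Away from the common zero set of $U$, evaluation defines a map $\widetilde M\dashrightarrow\mathbb P(U^*)$, equivariant under $\Pi$ and $\mathfrak s$. Since $\Lambda_{\mathbb R}$ acts trivially on $\mathbb P(U^*)$, it descends to a map $\varphi:\widetilde Y\dashrightarrow\mathbb P(U^*)$. Wherever $\varphi$ is defined,
$$d\ \ge\ \operatorname{rk}d\varphi_y\ \ge\ \dim S\varphi(y)\ \ge\ \dim\check Y\ \ge\ d.$$
The third inequality holds because every orbit closure contains $\check Y$. It is strict unless $\varphi(y)\in\check Y$.

Thus $\varphi$ is a local biholomorphism to $\check Y$ wherever it is defined. The algebra $\mathfrak l$ is the pullback under $\varphi$ of the algebra of fundamental fields of $S$ on $\check Y$. It is therefore transitive at a general point. It is normalized by $\Gamma$, because $\Gamma$ acts on $\check Y$ through $S$.

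By Proposition 6, $\mathfrak l$ is transitive everywhere. The common zero set of $U$ in $\widetilde Y$ is $\mathfrak l$-invariant, so it is empty. Hence $\varphi$ is the developing map of a structure on $Y$ modelled on $\check Y$.

The Killing orthogonal of a parabolic subalgebra is its nilradical. So the last assertion of Proposition 6 says that this model is cominuscule. By (R5), $\widetilde Y$ is a bounded symmetric domain.

The simple factors of $\mathfrak l$ give a holomorphic splitting $TY=\bigoplus T_i$, which is parallel by (R4). At each point the $T_i$ are pairwise nonisomorphic irreducible isotropy modules. Every $\mathfrak l$-invariant subbundle of $T\widetilde Y$ is therefore a sum of some of the $T_i$.

### The period map is totally geodesic

We use the monodromy argument of Deligne and André.

Let $F_0$ be the kernel of $\Lambda_{\mathbb C}\to\mathfrak a$. For $x$ lying over $y$ we have $F_y/F_0=\mathfrak a\cap\mathfrak g_x$. We may therefore view the period map $p$ as a map to a Grassmannian of $\mathfrak a$, and it is $\mathfrak s$-equivariant.

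Since $\mathfrak s$ is transitive on $\widetilde Y$ with parabolic isotropy, $p$ is a submersion onto an open subset of a compact $S$-orbit $O$. Thus $O$ is the Zariski closure of $p(\widetilde Y)$.

Let $H\subset\mathrm{Sp}(\Lambda_{\mathbb C})$ be the Zariski closure of $\Gamma$. It is defined over $\mathbb R$, and we may assume it connected. It preserves $O$, because $\Gamma$ does. Its image in $\mathrm{GL}(\mathfrak a)$ equals that of $A$, and so contains that of $S$. Hence $O$ is an $H$-orbit.

By (R7), $H$ is reductive, so it is the pointwise stabilizer of its invariant tensors. These tensors form Hodge substructures, so the Hodge circle at any $y$ normalizes $H$. Thus $\operatorname{Lie}H_{\mathbb R}$ is a Hodge substructure of $\mathfrak{sp}(\Lambda_{\mathbb R})$. In particular it is stable under the Cartan involution at $p(y)$.

The orbit $D_y=H_{\mathbb R}^0\,p(y)$ is therefore complete and totally geodesic in $\mathfrak S$. Its tangent space is $(\operatorname{Lie}H)^{-1,1}=T_{p(y)}O$, so $D_y$ is open in $O$. Two such orbits are equal or disjoint. By connectedness they all equal one orbit $D$, and $p:\widetilde Y\to D$ is a submersion.

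The kernel of $dp$ is $\mathfrak l$-invariant, so it is a sum of some of the $T_i$. De Rham's theorem gives a $\Gamma$-invariant decomposition $\widetilde Y=\Omega'\times\Omega''$ in which $p$ factors through a local biholomorphism $\Omega'\to D$.

The pullback of the metric of $D$ is invariant under $\Gamma$, which acts cocompactly on $\Omega'$. This metric is therefore complete, and $\Omega'\to D$ is a covering. Since $D$ is simply connected, it is a biholomorphism. So $M$ is of Kuga type. ∎

## 8. End of the proofs

**(a) implies (b).** Pull back the fundamental vector fields of $G$ by the developing map.

**(c) implies (a).** Finite étale covers of manifolds of Kuga type are again of Kuga type. So we may take a Galois cover $M_1\to M$ of Kuga type, with fibration $M_1\to Y$.

Every holomorphic map from a torus to $Y$ is constant, so the Galois group permutes the fibres. Hence $\pi_1(M)$ normalizes the action of $\Lambda_{\mathbb R}$ on $\widetilde M$ by fibrewise translations. Apply Lemma 3 to $M$. The resulting holomorphic section identifies $\widetilde M$ with the vector bundle $\Lambda_{\mathbb C}/F$ over $\Omega'\times\Omega''$. The group $\pi_1(M)$ acts through $\Lambda_{\mathbb R}\rtimes\Gamma$, with $\Gamma$ acting linearly on the fibres. Moreover $\Gamma$ preserves the product $\Omega'\times\Omega''$, because it preserves the fibres of $p$ and the Bergman metric.

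The Zariski closure of $p(\widetilde Y)$ in the Grassmannian of $\Lambda_{\mathbb C}$ is the compact dual $\check\Omega'$. It is homogeneous under its stabilizer $G'\subset\mathrm{GL}(\Lambda_{\mathbb C})$, which contains the image of $\Gamma$. Let $\check\Omega''$ be the compact dual of $\Omega''$, and put
$$X=\{(F,w):F\in\check\Omega',\ w\in\Lambda_{\mathbb C}/F\}\times\check\Omega'',\qquad G=(\Lambda_{\mathbb C}\rtimes G')\times\operatorname{Aut}\check\Omega''.$$
Then $G$ is transitive on $X$, the manifold $\widetilde M$ is an open subset of $X$, and $\pi_1(M)$ acts through $G$. This proves Theorem A. ∎

**Proof of Theorem B.** By (R1), the structure on $M$ is lifted, along a bundle of flag manifolds, from a locally homogeneous structure on a compact Kähler manifold $M'$ with no rational curve. Theorem A applies to $M'$. As just shown, $\widetilde{M'}$ is a holomorphic vector bundle over a bounded symmetric domain $\Omega$.

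By Grauert's Oka principle, $\widetilde{M'}\cong\Omega\times\mathbb C^g$. This manifold is contractible and Stein, so the pullback of the flag bundle to it is also holomorphically trivial. Flag manifolds are simply connected, so this pullback is $\widetilde M$. ∎
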